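\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cP}{\mathcal{P}_2}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\title{Classification of the Mean Field Limits of Fully Nonlinear Parabolic Equations}
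\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all mean field limits of fully nonlinear parabolic equations on $(\R^d)^N$ that satisfy a structure condition uniformly in $N$. The dependence on the whole Hessian is otherwise arbitrary. Every sequence of permutation symmetric equations has a subsequence whose solutions converge to the unique viscosity solution of a second order equation in the Wasserstein space. The limit equation is of Isaacs type, with idiosyncratic and common noise, and every Wasserstein equation with the same structure condition occurs as a limit. Even without symmetry, the solutions converge if and only if the operators converge on cylinder functions. No convexity, nondegeneracy or independence is assumed. The main tool is a smooth substitute for the squared Wasserstein distance which retains its Hessian inequality.
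\end{abstract}

\section{Introduction}

The aim of this paper is to find all possible limits, as $N\to\infty$, of the equations
\begin{equation}\label{eqN}
\left\{\begin{aligned}
&\p_tV^N+F_N(t,x,DV^N,D^2V^N)=0,&&(t,x)\in(0,T)\times(\R^d)^N;\\
&V^N(T,x)=g\Big(\frac1N\sum_{i=1}^N\delta_{x_i}\Big),&&x\in(\R^d)^N,
\end{aligned}\right.
\end{equation}
and to decide when a limit exists. Here $(DV)_i=N\p_{x_i}V$ and $(D^2V)_{ij}=N\p^2_{x_ix_j}V$. No formula is prescribed for $F_N$. We impose only a version of the structure condition of \cite{CIL} which is uniform in $N$ (Assumption (A) in Section 2.3). It holds for every control problem or zero-sum game with Lipschitz coefficients in which each particle has bounded drift and variance. The $dN\times dN$ covariance matrix of the noise is otherwise free, and the players may control it. The candidate limits are the equations
\begin{equation}\label{eqW}
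\p_tu+F(t,\mu,\p_\mu u,\p_x\p_\mu u,\p^2_\mu u)=0\ \text{ in }(0,T)\times\cP(\R^d),\qquad u(T,\cdot)=g.
\end{equation}
We obtain two main results.
\begin{enumerate}[(1).]
\item \emph{Classification} (Theorem \ref{main1}). The permutation symmetric equations \eqref{eqN} form a relatively compact family. Its limit points are exactly the equations \eqref{eqW} which satisfy the same structure condition. Each of them is well posed, and its Hamiltonian is a min-sup of McKean--Vlasov generators. Thus the splitting of the noise into an idiosyncratic and a common part is a consequence of symmetry.
\item \emph{Criterion for convergence} (Theorem \ref{main2}). With or without symmetry, the solutions of \eqref{eqN} converge if and only if $F_N$ converges on smooth cylinder functions of the empirical measure. In other words, the formal mean field limit is always the true one.
\end{enumerate}
It follows, for instance, that the limit of a game is unchanged when independent noises are replaced by adversarially correlated ones with vanishing average correlation. We also deduce an invariance principle for games in discrete time, and a reduction of every symmetric equation to one with a bounded number of particles.

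For control problems with independent idiosyncratic noises, the mean field limit was proved by probabilistic methods by Lacker \cite{La} and by Djete, Possama\"i and Tan \cite{DPT}. See Munoz \cite{Mu} for optimal rates. On the analytic side, Gangbo, Mayorga and \'Swi\k{e}ch \cite{GMS} and \'Swi\k{e}ch and Wessels \cite{SW} treated equations without idiosyncratic noise by lifting them to a Hilbert space. Daudin, Jackson and Seeger \cite{DJS} proved well-posedness and convergence for semilinear equations with nonconvex Hamiltonians on the torus, and error estimates appear in \cite{BEZrate,DJS2}. The work closest to our criterion is that of Talbi \cite{Ta}. Following Barles and Souganidis \cite{BS}, he showed that consistency implies convergence for operators depending on the diagonal blocks of the Hessian, provided that the limit equation has a comparison principle.

The available comparison principles rely on particular forms of the equation. Cosso, Gozzi, Kharroubi, Pham and Rosestolato \cite{CGKPR} compare with smooth approximations of the value function of a control problem. Cheung, Tai and Qiu \cite{CTQ}, whose paper is our starting point, carried this out with additive common noise by testing supersolutions on $\cP(\R^d\times A)$, where $A$ is the action set. State dependent common noise was added in \cite{BCEQTZ}. Doubling of variables in Fourier metrics was introduced by Soner and Yan \cite{SY}. In \cite{BEZ,BEHZ,BEHZ2} it is combined with Ishii's lemma in finitely many prescribed directions of common noise. Daudin and Seeger \cite{DS} and Bertucci and Lions \cite{BL} double the variables with $\cW_2^2$ for semilinear equations, using an entropy penalization. Zhou, Touzi and Zhang \cite{ZTZ} allow controlled volatilities in Bellman equations posed on a space of processes. A classification cannot use any such form, because the limit Hamiltonian is produced by compactness and is known only through the inequalities it inherits.

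The heart of the proof is therefore a comparison theorem under the structure condition alone. This requires a smooth function $\Phi\approx\frac12\cW_2^2$ whose Hessian in the direction $(\xi,\eta)$ is almost bounded by $\E|\xi-\eta|^2$. As in \cite{BEZvar,CTQ}, we first regularize the measures by convolution. The resulting functions satisfy the Hessian inequality only in the limit, for a fixed direction and a fixed pair of absolutely continuous measures. We observe that Mazur's lemma turns this pointwise statement into a uniform one, for a suitable average over many scales of regularization. We then force the maximum points of the doubled problem to have bounded densities by a linear perturbation with a random slope. This step is related to Jensen's lemma and to the regularity of Wasserstein barycenters \cite{AC}.

The argument gives no rate of convergence. Our test functions may depend on labels of the particles, much as those of \cite{CTQ} depend on actions. We do not claim uniqueness when only unlabelled tests are allowed. The equivalence in the convergence criterion does not involve any notion of solution on $\cP(\R^d)$.

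Section 2 contains the setting and the assumptions. Section 3 studies limits of operators. The function $\Phi$ is built in Section 4. Section 5 gives estimates for \eqref{eqN} which are uniform in $N$, and Section 6 proves existence and comparison for \eqref{eqW}. The main theorems and their consequences are in Section 7.

\section{Preliminaries}

\subsection{Setting and Notation}

Let $\Omega=(0,1)$ with Lebesgue measure, and let $\E$ be the integral over $\Omega$. Expectations on auxiliary probability spaces are written $\bE$. We put $H=L^2(\Omega;\R^d)$, with scalar product $\la\cdot,\cdot\ra$ and norm $\|\cdot\|$. The $L^p$ norm is $\|\cdot\|_p$. The law of $X$ is $\cL(X)$, and a function $u$ on $\cP=\cP(\R^d)$ is identified with $X\mapsto u(\cL(X))$. The space $\cP$ carries the distance $\cW_2$. With $M_4(\mu)=\int|x|^4d\mu$, the sets $\{M_4\le R\}$ are compact in $\cP$.

We identify $(\R^d)^N$ with the subspace $H_N\subset H$ of functions which are constant on each $I_i=(\frac{i-1}N,\frac iN)$. Averaging over these intervals is denoted by $\Pi_N$. For $x\in H_N$, the law $\cL(x)$ is the empirical measure. Moreover, $\cW_2(\cL(x),\cL(y))$ is the minimum of $\|x-\pi y\|$ over permutations $\pi$. The derivatives in \eqref{eqN} are the gradient and the Hessian for the scalar product of $H$. A symmetric operator $A$ on $H_N$ is identified with its quadratic form $A[\xi]=\la A\xi,\xi\ra$.

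We use three classical results.
\begin{itemize}
\item \emph{Transfer} \cite[Theorem 6.10]{Ka}. If $\vartheta$ is uniform on $(0,1)$ and independent of $X$, then every joint law with first marginal $\cL(X)$ is the law of $(X,G(X,\vartheta))$ for some Borel map $G$.
\item \emph{Brenier's theorem} \cite[Theorem 9.4]{Vi}. If $\mu,\nu\in\cP$ and $\mu$ is absolutely continuous, then the optimal coupling is unique in law. It has the form $(X,\nabla\psi(X))$ with $\psi$ convex.
\item \emph{Theorem on sums} \cite[Theorem 3.2]{CIL}. Let $\hat u,-\hat v$ be upper semicontinuous functions of finitely many variables, and let $\psi$ be smooth. Suppose that $\hat u(z)-\hat v(z')-\psi(z,z')$ has a local maximum at $(\bar z,\bar z')$. Then for each $\e'>0$ there are symmetric matrices with
\[
\operatorname{diag}(S,-S')\le D^2\psi(\bar z,\bar z')+\e'I
\]
and the following property. There are points $z_n\to\bar z$ and quadratic polynomials $\chi_n$ such that $\hat u-\chi_n$ has a local maximum at $z_n$, and
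\[
\big(\hat u(z_n),D\chi_n(z_n),D^2\chi_n\big)\to\big(\hat u(\bar z),D_z\psi(\bar z,\bar z'),S\big).
\]
The same holds for $\hat v$ with local minima and the limit $(\hat v(\bar z'),-D_{z'}\psi(\bar z,\bar z'),S')$. By truncation, $\hat u$ and $-\hat v$ may take the value $-\infty$ away from the maximum point.
\end{itemize}

\subsection{Derivatives in the Wasserstein Space}

A \emph{form} is a pair $A=(\Gamma,\Lambda)$, where $\Gamma\in L^1(\Omega;\R^{d\times d})$ and $\Lambda\in L^1(\Omega^2;\R^{d\times d})$ satisfy $\Gamma^\top=\Gamma$ and $\Lambda(\omega',\omega)=\Lambda(\omega,\omega')^\top$. It acts on bounded $\xi\in H$ by
\[
A[\xi]=\E[\xi\cdot\Gamma\xi]+\iint\xi(\omega)\cdot\Lambda(\omega,\omega')\xi(\omega')\,d\omega\,d\omega'.
\]
We write $A\le B$ if $A[\xi]\le B[\xi]$ for all such $\xi$. A scalar function $\theta\in L^1$ is identified with the form $\E[\theta|\xi|^2]$. With this convention,
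\begin{equation}\label{dom}
\pm A\le|\Gamma|+\int|\Lambda(\cdot,\omega')|\,d\omega'.
\end{equation}
A \emph{jet} is a pair $J=(P,A)$ with $P\in L^1(\Omega;\R^d)$. Jets form a separable Banach space $\cJ$ under the norm $\|P\|_1+\|\Gamma\|_1+\|\Lambda\|_1$.

\begin{definition}
A cylinder function is a function $\varphi(\mu)=\chi(\int f\,d\mu)$ with $f\in C_c^\infty(\R^d;\R^k)$ and $\chi$ smooth. A test function is a function on $(0,T)\times H$ of the form
\[
\varphi(t,X)=\chi\big(t,\E[f(\cdot,X)]\big)+\e\|X\|_4^4,\qquad\e\ge0.
\]
Here $\chi$ is smooth, and $f:\Omega\times\R^d\to\R^k$ is Borel and $C^3$ in $x$. We require $f(\cdot,0)$ and the $x$-derivatives of $f$ of orders one to three to be bounded.
\end{definition}

Wherever $\varphi$ is finite, its jet $(D\varphi,D^2\varphi)=(P,\Gamma,\Lambda)$ is
\begin{gather*}
P=\sum_j\p_j\chi\,\nabla f_j(\cdot,X)+4\e|X|^2X,\qquad
\Gamma=\sum_j\p_j\chi\,\nabla^2f_j(\cdot,X)+4\e\big(|X|^2I_d+2XX^\top\big),\\
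\Lambda(\omega,\omega')=\sum_{j,l}\p^2_{jl}\chi\,\nabla f_j(\omega,X(\omega))\nabla f_l(\omega',X(\omega'))^\top.
\end{gather*}
It depends continuously on $(t,X)$ for the $L^3$ norm, and for the $L^2$ norm if $\e=0$. For a cylinder function, $P,\Gamma,\Lambda$ are the $L$-derivatives $\p_\mu\varphi,\p_x\p_\mu\varphi,\p^2_\mu\varphi$ evaluated along $X$. The restriction of $\varphi$ to $H_N$ has gradient $\Pi_ND\varphi$ and Hessian $D^2\varphi|_{H_N}$. These are meant whenever $\varphi$ is inserted into $F_N$.

\subsection{Assumptions and the Equations}

Fix $T>0$, $K\ge1$ and $\gamma\in(0,1]$. An \emph{$N$-particle operator} is a real function $F(t,x,p,A)$ of $t\in[0,T]$, $x,p\in H_N$ and a quadratic form $A$ on $H_N$. A \emph{Hamiltonian} is a real function $F(t,x,p,A)$ on $[0,T]\times H\times\cJ$. The following assumptions apply to both. The vectors $\xi,\eta$ range over $H_N$ in the first case, and over bounded elements of $H$ in the second.

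\begin{assumption}\textbf{\textup{(A).}}
\begin{enumerate}[(1).]
\item We have $|F(t,x,0,0)|\le K$. If $0\le\theta\in L^1$ and $A-B\le\theta$, then
\begin{equation}\label{A1}
F(t,x,p,A)-F(t,x,q,B)\le K\big(\|p-q\|_1+\E\theta\big).
\end{equation}
\item If $p\in H$, $\alpha\ge0$ and $A[\xi]-B[\eta]\le\alpha\|\xi-\eta\|^2$ for all $\xi,\eta$, then
\begin{equation}\label{A2}
F(t,x,p,A)-F(s,y,p,B)\le K\big(\alpha\mathsf d^2+(1+\|p\|)\mathsf d\big),\qquad\mathsf d=\|x-y\|+|t-s|^\gamma.
\end{equation}
\end{enumerate}
\end{assumption}

\begin{assumption}\textbf{\textup{(B).}}
An $N$-particle operator is invariant under simultaneous permutations of the particles in $x,p,A$. A Hamiltonian is invariant under the composition of $x,p,\Gamma,\Lambda$ with any measure preserving map of $\Omega$.
\end{assumption}

Let $\cF_N$ and $\cF_\infty$ be the sets of $N$-particle operators and of Hamiltonians satisfying (A) and (B). The nonlinear term in \eqref{eqW} stands for $F(t,X,Du,D^2u)$ with $\cL(X)=\mu$. Terminal data $g$ are always bounded and $\cW_2$-Lipschitz.

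\begin{remark}\label{isaacs}
Assumption (A) is preserved by infima and suprema. It therefore holds for
\begin{equation}\label{game}
F_N(t,x,p,A)=\inf_a\sup_{a'}\Big\{f^{aa'}(t,x)+\la b^{aa'}(t,x),p\ra+\tfrac12\bE A\big[\xi^{aa'}(t,x)\big]\Big\},
\end{equation}
where $\xi^{aa'}(t,x)$ is a random element of $H_N$, under the following conditions. The quantities $|f|$, $|b_i|$ and $\bE|\xi_i|^2$ are at most $K$. Between $(t,x)$ and $(s,y)$, the increments satisfy $|\Delta f|,\|\Delta b\|\le K\mathsf d$ and $\bE\|\Delta\xi\|^2\le K\mathsf d^2$. Nothing is assumed about the dependence among $\xi_1,\dots,\xi_N$.
\end{remark}

In what follows, $N$ runs through any sequence of integers tending to infinity.

\begin{definition}
An $N$-particle operator $F_N$ induces the Hamiltonian
\[
\overline F_N(t,X,P,A)=F_N(t,\Pi_NX,\Pi_NP,A|_{H_N}).
\]
We write $F_N\to F$ if $\overline F_N\to F$ pointwise. We write $V^N\to u$ if, for every compact $\mathcal C\subset\cP$, we have $V^N(t,x)-u(t,\cL(x))\to0$ uniformly over $t$ and over $x\in H_N$ with $\cL(x)\in\mathcal C$.
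\end{definition}

If $F_N$ satisfies (A), then so does $\overline F_N$, because $\Pi_N$ is a contraction of $L^1$ and of $L^2$.

\section{Basic Properties of the Operators}

\begin{lemma}\label{equi}
A Hamiltonian satisfying (A) is $K$-Lipschitz in $J\in\cJ$. If $\|P\|_\infty+\|\Gamma\|_\infty+\|\Lambda\|_\infty\le R$, then for every $\e>0$,
\begin{equation}\label{mod}
|F(t,X,J)-F(s,Y,J)|\le K\big(\e+(R+R^2/\e)\mathsf d^2+(1+R)\mathsf d\big).
\end{equation}
Hence the Hamiltonians satisfying (A) are pointwise bounded and equicontinuous at every point.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{dom} and \eqref{A1}. For the second, note that
\[
A[\xi]-A[\eta]\le2R\|\eta\|\|\xi-\eta\|+R\|\xi-\eta\|^2\le\e\|\eta\|^2+(R+R^2/\e)\|\xi-\eta\|^2.
\]
Apply \eqref{A2} with $B=A+\e$, and then \eqref{A1}. The last claim follows since bounded jets are dense.
\end{proof}

We call $(X,J)$ a \emph{step point} of order $n$ if $X,P,\Gamma$ are constant on the $n$ intervals $I_i$ and $\Lambda$ is constant on their products. Step points are dense in $H\times\cJ$.

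\begin{prop}[Compactness]\label{compact}
Every sequence $F_N\in\cF_N$ has a subsequence converging to some $F\in\cF_\infty$.
\end{prop}

\begin{proof}
Lemma \ref{equi} and separability give a subsequential limit $F$, which satisfies (A). By continuity it suffices to check (B) at a step point $(X,J)$ of order $n$.

Composition with a measure preserving map $\tau$ replaces the partition $(I_i)$ by $(\tau^{-1}I_i)$ and keeps the values. Approximate both partitions in measure by partitions whose cells are unions of intervals of the grid of mesh $1/N$. After moving $o(N)$ intervals, corresponding cells contain equally many intervals. The two resulting step points of order $N$ differ by a permutation, so $\overline F_N$ takes the same value at both. Now let $N\to\infty$ and use equicontinuity.
\end{proof}

For the converse, let $A=(A_{ij})$ be a symmetric operator on $H_N$. Define the form $\iota_NA=(\Gamma,\Lambda)$ by
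\[
\Gamma=A_{ii}\ \text{ on }I_i,\qquad\Lambda=NA_{ij}\mathbf 1_{\{i\ne j\}}\ \text{ on }I_i\times I_j.
\]

\begin{prop}[Recovery]\label{recovery}
If $F\in\cF_\infty$, then $F_N(t,x,p,A)=F(t,x,p,\iota_NA)$ belongs to $\cF_N$, and $F_N\to F$.
\end{prop}

\begin{proof}
Let $\omega_i$ be independent and uniform on $I_i$, and put $\xi^\#=(\xi(\omega_1),\dots,\xi(\omega_N))\in H_N$. Then $(\iota_NA)[\xi]=\bE A[\xi^\#]$. Apply the hypotheses of \eqref{A1} and \eqref{A2} to $\xi^\#,\eta^\#$ and take expectations. We obtain the same hypotheses for $\iota_NA$ and $\iota_NB$, with $\Pi_N\theta$ in place of $\theta$. So $F_N$ satisfies (A), and (B) is clear.

For any form $A=(\Gamma,\Lambda)$, we have
\begin{equation}\label{iota}
\iota_N(A|_{H_N})\to A\quad\text{in }L^1\times L^1.
\end{equation}
Indeed, the left side differs from the averages of $\Gamma$ and $\Lambda$ over the grid by at most $2\sum_i\iint_{I_i\times I_i}|\Lambda|$ in norm, and this tends to zero. Since $F$ is continuous, $F_N\to F$.
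\end{proof}

\begin{lemma}\label{dense}
The points $(X,D\varphi(X),D^2\varphi(X))$, with $\varphi$ a cylinder function, are dense in $H\times\cJ$.
\end{lemma}

\begin{proof}
Step points at which the values $x_1,\dots,x_n$ of $X$ are distinct are dense. Given one, choose $f_0\in C_c^\infty$ with gradient $P_i$ and Hessian $\Gamma_i$ at each $x_i$. Choose $f_i\in C_c^\infty(\R^d;\R^d)$ equal to $x-x_i$ near $x_i$ and to zero near the other points. The cylinder function
\[
\varphi(\mu)=\int f_0\,d\mu+\frac12\sum_{i,j=1}^n\Big(\int f_i\,d\mu\Big)\cdot\Lambda_{ij}\Big(\int f_j\,d\mu\Big)
\]
has the prescribed jet at $X$.
\end{proof}

Let $\mathfrak G$ be the set of \emph{McKean--Vlasov generators}
\begin{equation}\label{gen}
\mathsf L(P,A)=\E[b\cdot P]+\frac12\E\tr(\sigma\sigma^\top\Gamma)+\frac12\sum_{k\ge1}A[\sigma^0_k].
\end{equation}
Here $b,\sigma^0_k:\Omega\to\R^d$ and $\sigma:\Omega\to\R^{d\times d}$ satisfy $|b|\le K$ and $\tr(\sigma\sigma^\top)+\sum_k|\sigma_k^0|^2\le2K$. The three terms come from a drift, an idiosyncratic noise and countably many common noises.

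\begin{prop}[Representation]\label{rep}
Every $F\in\cF_\infty$ satisfies
\[
F(t,X,J)=\min_{J'\in\cJ}\sup_{\mathsf L\in\mathfrak G}\big\{F(t,X,J')+\mathsf L(J-J')\big\}.
\]
If $F$ is affine in $J$, then $F(t,X,\cdot)-F(t,X,0)\in\mathfrak G$.
\end{prop}

\begin{proof}
The function $\mathfrak n(P,A)=K\|P\|_1+K\inf\{\E\theta:\theta\ge0,\ A\le\theta\}$ is sublinear, and \eqref{A1} reads $F(t,X,J)-F(t,X,J')\le\mathfrak n(J-J')$. By the Hahn--Banach theorem, both claims follow once every linear functional $\mathsf L\le\mathfrak n$ is shown to lie in $\mathfrak G$.

Such a functional is continuous by \eqref{dom}. Hence
\[
\mathsf L(P,A)=\E[b\cdot P]+\frac12\E\tr(a\Gamma)+\frac12\iint\tr(c^\top\Lambda),
\]
where $a,c$ are bounded and symmetric, and $|b|\le K$. Testing with $A=\theta$ gives $\tr a\le2K$. Moreover, $\mathsf L(0,A)\ge0$ whenever $A\ge0$.

The forms $\la G,\xi\ra^2$ with $G\in H$ show that $c$ is a nonnegative kernel. By the spectral theorem, $c(\omega,\omega')=\sum_k\sigma_k^0(\omega)\sigma_k^0(\omega')^\top$. For an interval $I$ and $e\in\R^d$, the form $\int_I(e\cdot\xi)^2-|I|^{-1}(\int_Ie\cdot\xi)^2$ is nonnegative. Therefore
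\[
\frac1{|I|}\int_Ie\cdot ae\ge\sum_k\Big(\frac1{|I|}\int_Ie\cdot\sigma_k^0\Big)^2.
\]
Lebesgue differentiation and Fatou's lemma give $a\ge\sum_k\sigma_k^0(\sigma_k^0)^\top$ almost everywhere. Taking for $\sigma$ the square root of the difference, we obtain \eqref{gen}.
\end{proof}

\section{A Smooth Substitute for the Wasserstein Distance}

Call $\Phi:\cP\times\cP\to[0,\infty)$ \emph{admissible} if it has the following properties. First, $\Phi(\mu,\nu)=\chi(\int f\,d\mu,\int f\,d\nu)$, where $\chi$ is smooth and $f:\R^d\to\R^k$ is bounded together with all its derivatives. Second, its partial gradients at $(X,Y)$ satisfy
\begin{gather}
\Phi(X+\xi,Y+\eta)\le\Phi(X,Y)+\la D_1\Phi,\xi\ra+\la D_2\Phi,\eta\ra+\|\xi\|^2+\|\eta\|^2,\label{semi}\\
\|D_i\Phi\|_4\le3+\|X\|_4+\|Y\|_4,\qquad i=1,2.\label{four}
\end{gather}
Admissible functions form a convex set. We write $D^2\Phi[\xi,\eta]$ for the second derivative of $s\mapsto\Phi(X+s\xi,Y+s\eta)$ at $s=0$.

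\subsection{Regularization at One Scale}

For $n\ge2$, let $\mathbb T=\R^d/n\mathbb Z^d$, and let $\cW_{\mathbb T}$ be its quadratic Wasserstein distance. Points and measures of $\R^d$ are projected to $\mathbb T$ without change of notation. Let $k_n$ be a Fej\'er kernel on $\mathbb T$ of such high order that $\int\operatorname{dist}(z,0)^4k_n(z)\,dz\le n^{-4}$.

Let $\mathcal T$ be the finite-dimensional affine space of real trigonometric polynomials with integral one whose frequencies occur in $k_n$. Let $\rho,\rho'$ be independent random elements of $\mathcal T$. We take their law to have a smooth density, compactly supported in the set of strictly positive polynomials. With $\tau=d^{-2}n^{-8}$, define
\[
\Phi_n(\mu,\nu)=\frac12\bE\Big[\cW_{\mathbb T}^2\big((1-\tau)\mu*k_n+\tau\rho,\ (1-\tau)\nu*k_n+\tau\rho'\big)\Big].
\]

\begin{lemma}\label{onescale}
The following hold.
\begin{enumerate}[(1).]
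\item Each $\Phi_n$ is admissible.
\item For each $R$, we have $\Phi_n\to\frac12\cW_2^2$ uniformly on $\{M_4\le R\}^2$.
\item Let $(X,Y)$ be an optimal coupling of two absolutely continuous measures with finite fourth moments. Then $D_1\Phi_n\to X-Y$ and $D_2\Phi_n\to Y-X$ in $H$. Moreover, for all $\xi,\eta\in H$,
\[
\limsup_{n\to\infty}D^2\Phi_n[\xi,\eta]\le\|\xi-\eta\|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1. Smoothness and a coupling.} The polynomial $\mu*k_n\in\mathcal T$ is an affine function of finitely many Fourier moments of $\mu$. Extend $\frac12\cW_{\mathbb T}^2$ by zero from pairs of nonnegative polynomials to $\mathcal T^2$. The expectation in $(\rho,\rho')$ convolves this bounded function with a smooth compactly supported density. Hence $\Phi_n$ has the required form.

Fix $\mu=\cL(X)$ and $\nu=\cL(Y)$, and work conditionally on $(\rho,\rho')$. Let $X_n\sim\mu$, and let $B$ be an independent Bernoulli variable of mean $1-\tau$. If $B=1$, let $\hat X\in\mathbb T$ be $X_n$ plus an independent variable of density $k_n$. If $B=0$, draw $\hat X$ independently from $\rho$. Define $(Y_n,B',\hat Y)$ from $\nu$ and $\rho'$ in the same way. Glue the two triples along an optimal coupling of $\hat X$ and $\hat Y$, chosen measurably in $(\rho,\rho')$ \cite[Corollary 5.22]{Vi}. Let $\Delta\in\R^d$ be a shortest representative of $\hat X-\hat Y$, and let $\vartheta$ be uniform and independent of everything else.

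Given $\xi,\eta\in H$, choose Borel maps $G,G'$ such that
\[
\xi_n=G(X_n,\vartheta),\quad\eta_n=G'(Y_n,\vartheta)\quad\text{satisfy}\quad\cL(X_n,\xi_n)=\cL(X,\xi),\quad\cL(Y_n,\eta_n)=\cL(Y,\eta).
\]
The conditional law of $\hat X+sB\xi_n$ is $(1-\tau)\cL(X+s\xi)*k_n+\tau\rho$, and likewise for $\hat Y+sB'\eta_n$. Therefore
\begin{equation}\label{upper}
\Phi_n(X+s\xi,Y+s\eta)\le\frac12\bE\big|\Delta+s(B\xi_n-B'\eta_n)\big|^2,\qquad s\in\R,
\end{equation}
with equality at $s=0$. Comparing derivatives at $s=0$ gives
\begin{equation}\label{ders}
\begin{gathered}
D_1\Phi_n=\bE[B\Delta\,|\,X_n=x]\big|_{x=X},\qquad D_2\Phi_n=-\bE[B'\Delta\,|\,Y_n=y]\big|_{y=Y},\\
D^2\Phi_n[\xi,\eta]\le\bE|B\xi_n-B'\eta_n|^2.
\end{gathered}
\end{equation}
Inequality \eqref{upper} at $s=1$ gives \eqref{semi}. The variable $e=\operatorname{dist}(\hat X,X_n)+\operatorname{dist}(\hat Y,Y_n)$ satisfies $\|e\|_4\le3/n$, by the choice of $k_n$ and $\tau$. Since $|\Delta|\le e+|X_n-Y_n|$, we obtain \eqref{four}. This proves (1).

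\textbf{Step 2. Proof of (2).} Suppose that $M_4(\mu),M_4(\nu)\le R$. On the event where $|X_n|$, $|Y_n|$ and $e$ are all less than $n/6$, we have $|\Delta-(X_n-Y_n)|\le e$. The complement has probability at most $C_Rn^{-4}$. H\"older's inequality then gives
\begin{equation}\label{delta}
\|\Delta-(X_n-Y_n)\|_2\le C_R/n.
\end{equation}
On the other hand, the triangle inequality for $\cW_{\mathbb T}$ gives $\sqrt{2\Phi_n}=\|\Delta\|_2\le\cW_2(\mu,\nu)+3/n$. As $\|X_n-Y_n\|_2\ge\cW_2(\mu,\nu)$, this proves (2). It also shows that $\|X_n-Y_n\|_2\to\cW_2(\mu,\nu)$.

\textbf{Step 3. Proof of (3).} By Brenier's theorem, $Y=\mathsf T(X)$ and $X=\mathsf T'(Y)$ for Borel maps $\mathsf T,\mathsf T'$, and the optimal plan is unique. By Step 2, the law of $(X_n,Y_n)$ converges weakly to this plan. Its marginals do not depend on $n$. Approximation by bounded continuous functions therefore shows that
\begin{equation}\label{stable}
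\bE|h(X_n,\vartheta)-h'(Y_n,\vartheta)|^2\to\int_0^1\E|h(X,r)-h'(Y,r)|^2dr
\end{equation}
for all $h\in L^2(\mu\otimes dr)$ and $h'\in L^2(\nu\otimes dr)$. In particular, $Y_n-\mathsf T(X_n)$ and $X_n-\mathsf T'(Y_n)$ tend to zero in $L^2$. By \eqref{delta} and $\tau\to0$, so does $B\Delta-(X_n-\mathsf T(X_n))$. Now \eqref{ders} gives the convergence of $D_1\Phi_n$, and $D_2\Phi_n$ is treated in the same way.

For the Hessian, we use the freedom in the choice of $G$ and $G'$. By transfer, $(X,\xi,\eta)$ has the law of $(X,G(X,\vartheta),G_2(X,\vartheta))$ with an independent uniform $\vartheta$. Take this $G$, and take $G'(y,r)=G_2(\mathsf T'(y),r)$. Then \eqref{stable} gives $\bE|\xi_n-\eta_n|^2\to\|\xi-\eta\|^2$. Also $\bE|(1-B)\xi_n|^2=\tau\|\xi\|^2$, and similarly for $\eta_n$. The claim follows from \eqref{ders}.
\end{proof}

\subsection{Averaging over Scales}

Let $\mathcal K_{R,M}$ be the compact set of measures with $M_4\le R$ and density at most $M$.

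\begin{theorem}\label{gauge}
For all $R,M,\delta>0$ there is an admissible $\Phi$ with the following properties.
\begin{enumerate}[(1).]
\item $|\Phi-\frac12\cW_2^2|\le\delta$ on $\{M_4\le R\}^2$.
\item Let $(X,Y)$ be an optimal coupling of two measures in $\mathcal K_{R,M}$. Then
\[
\|D_1\Phi-(X-Y)\|+\|D_2\Phi+(X-Y)\|\le\delta.
\]
Moreover, there is $\theta\ge0$ with $\E\theta\le2\delta$ such that, for all bounded $\xi,\eta$,
\begin{equation}\label{hess}
D^2\Phi[\xi,\eta]\le\|\xi-\eta\|^2+\E\big[\theta(|\xi|^2+|\eta|^2)\big].
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal Y$ be the set of laws of $(X,Y,\zeta)$, where $(X,Y)$ is as in (2) and $\zeta=(\xi,\eta)$ satisfies $\|\zeta\|_4\le1$. It is a compact subset of $\cP(\R^{4d})$. For admissible $\Phi$, define on $\mathcal Y$ the function
\[
e_\Phi=\|D_1\Phi-(X-Y)\|+\|D_2\Phi+(X-Y)\|+\big(D^2\Phi[\xi,\eta]-\|\xi-\eta\|^2\big)^+.
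\]
The explicit form of the derivatives shows that $e_\Phi\in C(\mathcal Y)$. Its value at each point is convex in $\Phi$.

By \eqref{semi}, \eqref{four} and Lemma \ref{onescale}(3), the functions $e_{\Phi_n}$ are uniformly bounded and tend to zero pointwise. By dominated convergence, they tend to zero weakly in $C(\mathcal Y)$. Mazur's lemma provides a finite convex combination with $\sum_nc_ne_{\Phi_n}\le\delta$ on $\mathcal Y$. It may be chosen to involve only indices so large that each $\Phi_n$ satisfies (1). Then $\Phi=\sum_nc_n\Phi_n$ satisfies (1), and $e_\Phi\le\delta$.

It remains to find $\theta$, which we do by Maurey's factorization argument \cite{Ma}. Fix $(X,Y)$ and put $Q[\zeta]=D^2\Phi[\xi,\eta]-\|\xi-\eta\|^2$. By homogeneity, $Q[\zeta]\le\delta\|\zeta\|_4^2$. For bounded $\zeta_1,\dots,\zeta_m$ and independent random signs $\epsilon_j$,
\[
\sum_jQ[\zeta_j]=\bE Q\Big[\sum_j\epsilon_j\zeta_j\Big]\le\delta\Big(\bE\Big\|\sum_j\epsilon_j\zeta_j\Big\|_4^4\Big)^{1/2}\le\sqrt3\,\delta\Big\|\sum_j|\zeta_j|^2\Big\|_2\le\max_{\theta\in\Theta}\sum_j\E[\theta|\zeta_j|^2],
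\]
where $\Theta=\{\theta\ge0:\|\theta\|_2\le2\delta\}$. Nonnegative weights can be absorbed into the $\zeta_j$. The minimax theorem thus gives one $\theta\in\Theta$ with $Q[\zeta_j]\le\E[\theta|\zeta_j|^2]$ for every $j\le m$. Since $\Theta$ is weakly compact, a single $\theta$ works for all bounded $\zeta$.
\end{proof}

\section{Estimates for the Finite-dimensional Equations}

Solutions of \eqref{eqN} are understood in the usual viscosity sense \cite{CIL}. Put $\la x\ra_\delta=(\delta^2+\|x\|^2)^{1/2}$. Its gradient has norm at most $1$, and its Hessian lies between $0$ and $1/\la x\ra_\delta$.

\begin{lemma}\label{finite}
Let $F_N$ satisfy (A), and let $g$ be $L$-Lipschitz with $|g|\le L$. Then \eqref{eqN} has a unique bounded continuous solution $V^N$. It is nondecreasing in $F_N$, and symmetric if $F_N$ is. Moreover,
\begin{equation}\label{lip}
|V^N|\le C,\qquad|V^N(t,x)-V^N(s,y)|\le C\big(\|x-y\|+|t-s|^{1/2}\big),
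\end{equation}
where $C$ depends only on $K,T,L$.
\end{lemma}

\begin{proof}
The argument is classical, and we only track the constants. Let $V$ be a subsolution bounded above and $V'$ a supersolution bounded below, both semicontinuous on $(0,s]\times H_N$. Suppose that $V(s,x)-V'(s,y)\le L\|x-y\|$. We claim that
\begin{equation}\label{dbl}
V(t,x)-V'(t,y)\le\ell(t)\|x-y\|,\qquad\ell(t)=(L+1)e^{4K(s-t)}.
\end{equation}
Otherwise, for all small $\delta,c,\e>0$, the function
\[
V(t,x)-V'(t,y)-\ell(t)\la x-y\ra_\delta-c/t-\e\la x\ra_1
\]
has a positive maximum, attained at some $t\in(0,s)$. The parabolic theorem on sums \cite[Theorem 8.3]{CIL} gives jets satisfying the hypothesis of \eqref{A2}, with $\alpha=2\ell/\la x-y\ra_\delta$ and $\|p\|\le\ell$. Using \eqref{A1} for the term in $\e$, we get
\[
c/T^2+4K\ell\la x-y\ra_\delta\le K(3\ell+1)\la x-y\ra_\delta+2K\e.
\]
This fails for small $\e$, which proves \eqref{dbl}.

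Inequality \eqref{dbl} gives comparison, hence uniqueness, monotonicity and symmetry. It also gives the Lipschitz bound. By \eqref{A1}, the functions $\pm(L+K(T-t))$ are barriers. For $L$-Lipschitz data $w$ at time $s$, so are
\[
w(y)\pm\big(L\la x-y\ra_\delta+K(1+L+L/\delta)(s-t)\big).
\]
These yield existence by Perron's method. With $w=V^N(s,\cdot)$, its Lipschitz constant in place of $L$, and $\delta=(s-t)^{1/2}$, they yield the estimate in time.
\end{proof}

\begin{lemma}\label{short}
Let $\varphi$ be a cylinder function and $\e>0$. There is $h_0>0$, independent of $N$, with the following property. If $F_N$ satisfies (A) and $V^N$ is the solution with data $\varphi$ at time $s$, then for $0<h\le h_0\wedge s$,
\[
\big|V^N(s-h,x)-\varphi(x)-hF_N(s,x,D\varphi(x),D^2\varphi(x))\big|\le2\e h.
\]
\end{lemma}

\begin{proof}
The jet of $\varphi$ is bounded in supremum norm, and is Lipschitz as a map from $H$ to $\cJ$. By Lemma \ref{equi}, the function $G(t,y)=F_N(t,y,D\varphi(y),D^2\varphi(y))$ is bounded and uniformly continuous, uniformly in $N$ and $F_N$. Put $m(y)=\|y-x\|^2/(1+\|y-x\|^2)$. There are thus $C$ and $h_0$ such that $|G(t,y)-G(s,x)|\le\e+Cm(y)$ for $0\le s-t\le h_0$.

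The gradient of $m$ and the operator norm of its Hessian are bounded by an absolute constant. After decreasing $h_0$, inequality \eqref{A1} shows that
\[
\varphi(y)+(s-t)\big[G(s,x)\pm(2\e+Cm(y))\big]
\]
are a supersolution and a subsolution for $s-t\le h_0$. Compare them with $V^N$ at $y=x$.
\end{proof}

\section{Viscosity Solutions in the Wasserstein Space}

\begin{definition}
Let $F\in\cF_\infty$, and let $u:[0,T]\times\cP\to\R$ be bounded and continuous.
\begin{enumerate}[(1).]
\item We call $u$ a viscosity subsolution of \eqref{eqW} if $u(T,\cdot)\le g$ and
\[
\p_t\varphi+F(t,X,D\varphi,D^2\varphi)\ge0
\]
whenever $\varphi$ is a test function and $u-\varphi$ has a finite local maximum at $(t,X)\in(0,T)\times H$.
\item We call $u$ a viscosity supersolution if $u(T,\cdot)\ge g$ and the opposite inequality holds whenever $-\varphi$ is a test function and $u-\varphi$ has a finite local minimum at $(t,X)$.
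\end{enumerate}
A viscosity solution has both properties.
\end{definition}

\subsection{Stability and Existence}

\begin{theorem}\label{stability}
Let $F_N\in\cF_N$ and $F_N\to F$. Let $V^N$ solve \eqref{eqN} with data $g_N$ which are uniformly bounded, uniformly Lipschitz, and converge pointwise to $g$. Then a subsequence of $V^N$ converges to a viscosity solution of \eqref{eqW}. In particular, \eqref{eqW} has a solution for every $F\in\cF_\infty$.
\end{theorem}

\begin{proof}
By Lemma \ref{finite}, $V^N$ is a function of $(t,\cL(x))$ which is Lipschitz for the distance $|t-s|^{1/2}+\cW_2$. Extend it to $[0,T]\times\cP$ with the same bounds. By the Arzel\`a--Ascoli theorem, a subsequence converges to some $u$ uniformly on compact sets, and $u(T,\cdot)=g$.

Suppose that $u-\varphi$ has a finite maximum at $(t_0,X_0)$ over a small closed ball $\mathcal B\subset(0,T)\times H$ centered there. Put
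\[
\psi_N(t,x)=\varphi(t,x)+(t-t_0)^2+\|x-\Pi_NX_0\|_4^4.
\]
Let $(t_N,x^N)$ maximize $V^N-\psi_N$ over the points of $\mathcal B$ with $x\in H_N$. The value at $(t_0,\Pi_NX_0)$ tends to $(u-\varphi)(t_0,X_0)$. Hence $\|x^N-\Pi_NX_0\|_4$ is bounded, and the laws $\cL(x^N)$ are relatively compact in $\cP$. It follows that $(V^N-u)(t_N,x^N)\to0$. The maximality of $(t_0,X_0)$ now implies
\[
(t_N-t_0)^2+\|x^N-\Pi_NX_0\|_4^4\to0.
\]
So the maximum is interior for large $N$, and
\begin{equation}\label{subN}
\p_t\psi_N+\overline F_N(t_N,x^N,D\psi_N,D^2\psi_N)\ge0.
\end{equation}
The jets of $\psi_N$ at $(t_N,x^N)$ converge in $\cJ$ to the jet of $\varphi$ at $(t_0,X_0)$. By Lemma \ref{equi}, we can pass to the limit in \eqref{subN}. The supersolution property is proved in the same way. The last assertion follows from Proposition \ref{recovery}.
\end{proof}

\subsection{Comparison and Uniqueness}

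\begin{theorem}\label{comparison}
Let $F\in\cF_\infty$. If $u$ is a viscosity subsolution and $v$ is a viscosity supersolution of \eqref{eqW}, then $u\le v$.
\end{theorem}

\begin{proof}
Suppose not. By continuity, there is $c>0$ such that for all small $\e\in(0,1]$,
\[
\mathfrak m=\sup_{(0,T]\times\cP}\big\{u(t,\mu)-v(t,\mu)-c/t-2\e M_4(\mu)\big\}>0.
\]
By compactness the supremum is attained, at some $(t_*,\mu_*)$. In Steps 1 and 2, $C$ depends only on $d$ and $\sup|u|+\sup|v|$. In particular, $M_4(\mu_*)\le C/\e$.

\medskip\noindent\textbf{Step 1. The doubled problem.} For $\alpha\ge1/\e$, let $\Phi$ be given by Theorem \ref{gauge} with
\[
R=C_1/\e,\qquad M=(6\alpha^2)^d,\qquad\delta=\alpha^{-2}.
\]
Here $C_1$ is a large constant with the same dependence as $C$, fixed in Step 2. Put $\lambda=\alpha^{2/\gamma}$ and
\begin{align*}
\Psi={}&u(t,X)-v(s,Y)-\frac ct-\frac\lambda2(t-s)^2-\e\big(\|X\|_4^4+\|Y\|_4^4\big)\\
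&-2\alpha\big(\|Z-X\|^2+\|W-Y\|^2\big)-\alpha\Phi(Z,W)+\frac1\alpha\big(\la U,Z\ra+\la U',W\ra\big).
\end{align*}
We maximize over $t\in(0,T]$, $s\in[0,T]$, $X,Y,Z,W\in H$, and all $U,U'$ which are uniformly distributed on $[-\frac12,\frac12]^d$.

Take $t=s=t_*$ and $X=Y=Z=W\sim\mu_*$, independent of $U,U'$. This gives $\sup\Psi\ge\mathfrak m-1/\alpha>-1$. Since $\Phi\ge0$, Young's inequality shows that on $\{\Psi\ge-1\}$,
\begin{equation}\label{apriori}
\frac ct+\lambda(t-s)^2+\e\big(\|X\|_4^4+\|Y\|_4^4\big)+\alpha\big(\|Z-X\|^2+\|W-Y\|^2\big)\le C.
\end{equation}
The function $\Psi$ depends only on $t,s$ and the two laws of $(X,Z,U)$ and $(Y,W,U')$. Under \eqref{apriori}, these laws are tight and $\Psi$ is upper semicontinuous for their weak convergence. So the maximum is attained, and from now on $t,s,X,Y,Z,W,U,U'$ denote a maximizer.

We glue the two triples so that $(Z,W)$ is an optimal coupling. We realize all six variables on $\Omega$ together with a further uniform variable independent of them, so that transfer is available.

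\medskip\noindent\textbf{Step 2. The laws of $Z$ and $W$ belong to $\mathcal K_{R,M}$.} The first order condition in $Z$ is
\[
4\alpha(Z-X)=U/\alpha-\alpha D_1\Phi(Z,W),
\]
and there is a similar one in $W$. Hence $Z-X$ and $W-Y$ are bounded, and \eqref{four} gives
\[
\|Z\|_4+\|W\|_4\le\|X\|_4+\|Y\|_4+C+\tfrac12\big(\|Z\|_4+\|W\|_4\big).
\]
By \eqref{apriori}, the fourth moments of $Z$ and $W$ are at most $C/\e$. The constant does not depend on $\Phi$, and we take $C_1$ larger than it.

Put $G(Z')=-2\alpha\|Z'-X\|^2-\alpha\Phi(Z',W)$. By \eqref{semi} and the first order condition,
\[
G(Z+\zeta)\ge G(Z)-\alpha^{-1}\la U,\zeta\ra-3\alpha\|\zeta\|^2.
\]
Let $\tilde U$ be any variable with the law of $U$. Comparing $(Z,U)$ with the competitor $(Z+\zeta,\tilde U)$, we find
\[
\la U-\tilde U,Z\ra\ge\la\tilde U-U,\zeta\ra-3\alpha^2\|\zeta\|^2.
\]
Choose $\zeta=\kappa(\tilde U-U)$ with $\kappa=1/(6\alpha^2)$. The right side becomes $\frac\kappa2\|\tilde U-U\|^2=\kappa\la U-\tilde U,U\ra$. Thus
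\[
\la U,Z-\kappa U\ra\ge\la\tilde U,Z-\kappa U\ra\qquad\text{for all such }\tilde U.
\]
By transfer, $(U,Z-\kappa U)$ is an optimal coupling. Brenier's theorem gives $Z=\kappa U+\nabla\psi(U)$ with $\psi$ convex. So $U$ is a $\kappa^{-1}$-Lipschitz function of $Z$, and $Z$ has density at most $\kappa^{-d}=M$. The same argument applies to $W$.

\medskip\noindent\textbf{Step 3. Behavior as $\alpha\to\infty$.} By Theorem \ref{gauge}(1), we have $\alpha\Phi(Z,W)\ge\frac\alpha2\|Z-W\|^2-1/\alpha$. Hence, for fixed $\e$,
\begin{align*}
\mathfrak m-o(1)\le{}&u(t,X)-v(s,Y)-\frac ct-\e\big(\|X\|_4^4+\|Y\|_4^4\big)\\
&-\frac\alpha2\big(\|X-Z\|^2+\|Z-W\|^2+\|W-Y\|^2\big).
\end{align*}
Together with \eqref{apriori}, this shows that $(t,\cL(X))$ and $(s,\cL(Y))$ have a common limit along a subsequence. The upper limit of the first line on the right is then at most $\mathfrak m$. So the second line tends to zero, and the limit point attains $\mathfrak m$.

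Since $\mathfrak m>0$ and $u(T,\cdot)\le v(T,\cdot)$, we have $t,s\in(0,T)$ for large $\alpha$. Also, $|t-s|^\gamma\le C/\alpha$ by \eqref{apriori}. With $p=\alpha(Z-W)$ and $\mathsf d=\|X-Y\|+|t-s|^\gamma$, we conclude that
\begin{equation}\label{small}
\alpha\mathsf d^2+(1+\|p\|)\mathsf d\to0.
\end{equation}

\medskip\noindent\textbf{Step 4. Reduction to finitely many moments.} Fix a large $\alpha$ in this subsequence, and write $\Phi(\mu,\nu)=\chi(\int f\,d\mu,\int f\,d\nu)$. With $\varrho(x)=|x|^4/(1+|x|^4)$, define
\begin{align*}
u_1(t',X')&=u(t',X')-c/t'-\e\|X'\|_4^4+\alpha^{-1}\la U,X'\ra-\E\varrho(X'-X),\\
v_1(s',Y')&=v(s',Y')+\e\|Y'\|_4^4-\alpha^{-1}\la U',Y'\ra+\E\varrho(Y'-Y),\\
\hat u(t',z)&=\sup\big\{u_1(t',X'):\E f(X'+Z-X)=z\big\},\\
\hat v(s',z')&=\inf\big\{v_1(s',Y'):\E f(Y'+W-Y)=z'\big\}.
\end{align*}
If $u_1(t_n,X_n)$ is bounded below, then $X_n$ is bounded in $L^4$. The laws of $(X_n,X,Z,U)$ then converge along a subsequence. By transfer, the limit is the law of some $(X',X,Z,U)$. It follows that $\hat u$ is upper semicontinuous, and that its supremum is attained when finite. The same holds for $-\hat v$.

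Vary $X$ and $Y$ in $\Psi$, keeping $Z-X$, $W-Y$, $U$ and $U'$ fixed. We see that
\[
\hat u(t',z)-\hat v(s',z')-\alpha\chi(z,z')-\tfrac\lambda2(t'-s')^2
\]
is maximal at $(t,\bar z,s,\bar z')$, where $\bar z=\E f(Z)$ and $\bar z'=\E f(W)$. We also see that $\hat u(t,\bar z)=u_1(t,X)$.

Apply the theorem on sums. It gives points $(t_n,z_n)\to(t,\bar z)$ and polynomials $\chi_n$. Let $X_n$ attain $\hat u(t_n,z_n)$. The term in $\varrho$ does not occur in $\Psi$, so maximality gives
\[
\E\varrho(X_n-X)\le\hat u(t,\bar z)-\hat u(t_n,z_n)+o(1)\to0.
\]
As $X_n$ is bounded in $L^4$, it converges to $X$ in $L^3$. Moreover, $u-\varphi_n$ has a local maximum at $(t_n,X_n)$, where $\varphi_n$ is the test function
\[
\varphi_n(t',X')=\chi_n\big(t',\E f(X'+Z-X)\big)+c/t'-\alpha^{-1}\la U,X'\ra+\E\varrho(X'-X)+\e\|X'\|_4^4.
\]
We pass to the limit in the subsolution inequality, noting that the first two derivatives of $\varrho$ vanish at zero. We argue in the same way for $v$. Writing $J_X$ for the jet of $\|\cdot\|_4^4$ at $X$, we obtain
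\begin{equation}\label{two}
\begin{aligned}
\lambda(t-s)-c/t^2+F\big(t,X,(\alpha D_1\Phi-U/\alpha,A)+\e J_X\big)&\ge0,\\
\lambda(t-s)+F\big(s,Y,(-\alpha D_2\Phi+U'/\alpha,B)-\e J_Y\big)&\le0.
\end{aligned}
\end{equation}
Here the derivatives of $\Phi$ are taken at $(Z,W)$, and
\begin{align*}
A[\xi]&=\alpha\sum_j\p_{z_j}\chi\,\E[\xi\cdot\nabla^2f_j(Z)\xi]+m\cdot Sm,&m&=\E[Df(Z)\xi],\\
B[\eta]&=-\alpha\sum_j\p_{z'_j}\chi\,\E[\eta\cdot\nabla^2f_j(W)\eta]+m'\cdot S'm',&m'&=\E[Df(W)\eta].
\end{align*}
The matrices $S,S'$ are the blocks in $z$ and $z'$ of those given by the theorem on sums. Thus $\operatorname{diag}(S,-S')\le\alpha D^2\chi+\e'I$. We choose $\e'$ so small that $\e'\sup|Df|^2\le1/\alpha$.

\medskip\noindent\textbf{Step 5. Conclusion.} By Step 2, Theorem \ref{gauge}(2) applies at $(Z,W)$. With $\theta'=\alpha\theta+1/\alpha$, it gives $\E\theta'\le3/\alpha$ and
\[
A[\xi]-B[\eta]\le\alpha D^2\Phi[\xi,\eta]+\frac{\|\xi\|^2+\|\eta\|^2}\alpha\le\alpha\|\xi-\eta\|^2+\E\big[\theta'(|\xi|^2+|\eta|^2)\big].
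\]
So $A-\theta'$ and $B+\theta'$ satisfy the hypothesis of \eqref{A2}. The same theorem shows that $\alpha D_1\Phi$ and $-\alpha D_2\Phi$ are within $1/\alpha$ of $p$. By \eqref{apriori}, the jets $\e J_X$ and $\e J_Y$ have norm at most $C\e^{1/4}$ in $\cJ$. Subtracting the inequalities \eqref{two} and using Assumption (A), we find
\[
\frac c{T^2}\le K\big(\alpha\mathsf d^2+(1+\|p\|)\mathsf d\big)+CK\big(\alpha^{-1}+\e^{1/4}\big).
\]
Let $\alpha\to\infty$, using \eqref{small}, and then $\e\to0$. This contradicts $c>0$.
\end{proof}

\section{Mean Field Limits}

\subsection{Classification and the Criterion for Convergence}

\begin{theorem}[Classification]\label{main1}
The following hold.
\begin{enumerate}[(1).]
\item Every sequence $F_N\in\cF_N$ has a subsequence converging to some $F\in\cF_\infty$. Conversely, every $F\in\cF_\infty$ is the limit of a sequence $F_N\in\cF_N$.
\item For every $F\in\cF_\infty$ and every $g$, equation \eqref{eqW} has a unique viscosity solution $u$. If $F_N\in\cF_N$ and $F_N\to F$, then $V^N\to u$.
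\item Every $F\in\cF_\infty$ is a min-sup of McKean--Vlasov generators, as in Proposition \ref{rep}. If the $F_N$ are affine in $(p,A)$, then their limit is a running cost plus a single generator \eqref{gen}.
\end{enumerate}
\end{theorem}

\begin{proof}
Item (1) consists of Propositions \ref{compact} and \ref{recovery}, and item (3) is Proposition \ref{rep}. For (2), Theorem \ref{stability} gives existence. It also shows that every subsequence of $V^N$ has a further subsequence converging to a solution. By Theorem \ref{comparison}, there is only one solution.
\end{proof}

Call a sequence $x^N\in H_N$ \emph{macroscopic} if $\cL(x^N)$ converges in $\cP$.

\begin{theorem}[Criterion for convergence]\label{main2}
Let $F_N$ be $N$-particle operators satisfying (A), not necessarily symmetric. The following are equivalent.
\begin{enumerate}[(1).]
\item For every $t$, every cylinder function $\varphi$ and every macroscopic sequence, the numbers $F_N(t,x^N,D\varphi(x^N),D^2\varphi(x^N))$ converge.
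\item For all $0\le t\le s\le T$, all data $g$ prescribed at time $s$ and every macroscopic sequence, the numbers $V^N(t,x^N)$ converge.
\end{enumerate}
In this case $F_N$ converges to some $F\in\cF_\infty$, which is determined by the limits in (1). Moreover, $V^N$ converges to the viscosity solution of \eqref{eqW}.
\end{theorem}

\begin{proof}
Assume (2). For $t>0$, Lemma \ref{short} shows that the sequence in (1) lies within $2\e$ of a convergent sequence, for every $\e>0$. Hence it converges. The case $t=0$ follows from \eqref{mod}.

Assume (1). Interlacing two sequences shows that the limit depends only on $t$, $\varphi$ and $\mu=\lim\cL(x^N)$. Call it $l(t,\mu,\varphi)$. Let $F_N^+$ and $F_N^-$ be the maximum and the minimum of $F_N(t,\pi x,\pi p,\pi A\pi^{-1})$ over all permutations $\pi$. Both belong to $\cF_N$.

Since $\varphi$ is symmetric, the value of $F_N^\pm$ on $\varphi$ at $\Pi_NX$ equals the value of $F_N$ on $\varphi$ at some permutation of $\Pi_NX$. It therefore tends to $l(t,\cL(X),\varphi)$. By Lemma \ref{equi}, every subsequential limit $F$ of $F_N^+$ or $F_N^-$ satisfies
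\[
F(t,X,D\varphi(X),D^2\varphi(X))=l(t,\cL(X),\varphi).
\]
By Lemma \ref{dense}, all these limits coincide. Proposition \ref{compact} now shows that $F_N^+$ and $F_N^-$ converge to the same $F\in\cF_\infty$. By Theorem \ref{main1}, their solutions $V^{N,\pm}$ converge to the same $u$. Finally, $F_N^-\le F_N\le F_N^+$, and $V^{N,-}\le V^N\le V^{N,+}$ by Lemma \ref{finite}.
\end{proof}

\begin{remark}
Both parts of Assumption (A) matter, already for $d=1$.

The $L^1$ norm in \eqref{A1} cannot be replaced by the $L^2$ norm. Take $F_N=N^{-1/2}\max_i|p_i|$ for even $N$ and $F_N=0$ for odd $N$. Then (1) holds with limit zero. For even $N$, however, one particle may move at speed $\sqrt N$. With $g=\cW_2(\cdot,\delta_0)\wedge1$, the values $V^N(t,0)$ alternate between $(T-t)\wedge1$ and $0$.

The constant in \eqref{A2} cannot be allowed to depend on $N$. Move each particle by a smooth field $b_N$ converging uniformly to $b(x)=|x|^{1/2}\wedge1$. Take $b_N(0)=0$ for even $N$ and $b_N>b$ for odd $N$. Then (1) holds, but the trajectories from the origin do not converge.
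\end{remark}

\subsection{Consequences}

We first remove independence and exchangeability from the usual models. Consider the particles
\[
dX^i=b\,dt+\sigma\,dW^i+\sigma^0dW^0,\qquad d\la W^i,W^j\ra=C_{ij}\,dt,
\]
where $W^0$ is independent of the other Brownian motions. The running reward is the average of $f$ over the particles. The coefficients of particle $i$ are evaluated at $(t,X^i,\mu_i(X))$, where $\mu_i(x)=\sum_jw^N_{ij}\delta_{x_j}$ for a doubly stochastic matrix $w^N$. In addition, $f,b,\sigma$ depend on the actions $a_i,a_i'$ of two players. All coefficients are bounded, Lipschitz in $(x,\mu)$ and $\gamma$-H\"older in $t$, uniformly in the actions.

The maximizing player also chooses $C$ from a set $\mathcal C_N$ of covariance matrices with $C_{ii}=I_d$. Let $F_N$ be the associated operator \eqref{game}. Thus $\xi_i=\sigma G^i+\sigma^0G^0$, where $(G^1,\dots,G^N)$ is centered Gaussian with covariance $C$ and $G^0$ is an independent standard Gaussian vector.

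\begin{corollary}\label{network}
Suppose that
\[
\big\|w^N-N^{-1}\mathbf 1\mathbf 1^\top\big\|_{\rm op}\to0\qquad\text{and}\qquad\sup_{C\in\mathcal C_N}\frac1{N^2}\sum_{i,j}|C_{ij}|\to0.
\]
Then $V^N$ converges to the unique viscosity solution of \eqref{eqW} with
\begin{equation}\label{limitgame}
F=\E\Big[\inf_a\sup_{a'}\Big\{f+b\cdot P+\frac12\tr(\sigma\sigma^\top\Gamma)\Big\}\Big]+\frac12\sum_kA[\sigma^0_k].
\end{equation}
Here $\sigma_k^0$ are the columns of $\sigma^0$, and the coefficients are evaluated at $(t,X,\cL(X))$.
\end{corollary}

\begin{proof}
Double stochasticity gives $N^{-1}\sum_i\cW_2^2(\mu_i(x),\mu_i(y))\le\|x-y\|^2$. So (A) holds for some $K$, by Remark \ref{isaacs}.

Let $\cL(x^N)\to\mu$. For bounded continuous $h$, the first hypothesis gives $N^{-1}\sum_i|\int h\,d(\mu_i-\mu)|^2\to0$. The averages $N^{-1}\sum_i\mu_i=\cL(x^N)$ have uniformly integrable second moments. Hence $N^{-1}\sum_i\cW_2(\mu_i,\mu)\to0$.

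On a cylinder function, $C$ enters $F_N$ only through the bounded kernel $\Lambda$, in a term of size $O(N^{-2}\sum_{i,j}|C_{ij}|)$. So condition (1) of Theorem \ref{main2} holds, with the limit given by \eqref{limitgame}. This Hamiltonian is continuous, and Lemma \ref{dense} identifies it with $F$.
\end{proof}

With one player and $\sigma^0=\sigma^0(t)$, the Hamiltonian \eqref{limitgame} is that of \cite{CTQ}. Neither $\cW_1$-Lipschitz continuity nor differentiability of the volatilities is needed here.

\begin{remark}
Two further examples use the whole Hessian.

Let $h:\R\to\R$ be nondecreasing and Lipschitz, and put $F_N=N^{-1}\tr h(A)$. This includes Pucci's operators and, for $h=\arctan$, the Lagrangian mean curvature flow. Assumption (A) follows from the monotonicity of eigenvalues. The Hessian of a cylinder function is block diagonal up to an operator of bounded rank and norm, which changes $F_N$ by $O(1/N)$. So the solutions converge, and $F=\E\tr h(\Gamma)$.

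Next let $d=1$ and $F_N=\frac12\sup\{\bE A[\xi]:\bE\xi_i^2=1\text{ for all }i\}$. This describes Brownian particles with completely unknown correlations. Then $F_N\to F$, where
\[
F=\frac12\E\Gamma+\frac12\sup_{\sigma:\Omega\to\ell^2,\ |\sigma|\le1}\iint\Lambda(\omega,\omega')\,\sigma(\omega)\cdot\sigma(\omega')\,d\omega\,d\omega'.
\]
Indeed, $\overline F_N\le F$ is clear. For the reverse bound, complete the $N$ values of $\Pi_N\sigma$ to unit vectors by adding components in new orthogonal directions. This changes the integrand only on $\bigcup_iI_i\times I_i$. The limit is thus a control problem with infinitely many controlled common noises.
\end{remark}

Our next consequence is a dimension-free counterpart of Peng's central limit theorem \cite{Pe}. Consider an $N$-particle game in discrete time, with step $h=h_N$ and one-step operator
\[
S_Nw(x)=\inf_a\sup_{a'}\big\{hf^{aa'}(x)+\bE w(x+\zeta^{aa'}(x))\big\}.
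\]
Assume that $S_N$ commutes with permutations and that $|\zeta_i|\le r_N$. Assume also that $f$, $b=h^{-1}\bE\zeta$ and $\xi=h^{-1/2}\zeta$ satisfy the bounds of Remark \ref{isaacs}. Let $F_N$ be the corresponding operator \eqref{game}. Applying $S_N$ to quadratic functions shows that $F_N$ is symmetric, so $F_N\in\cF_N$.

\begin{theorem}[Invariance principle]
Suppose that $h_N\to0$ and $r_N\to0$, at arbitrary speeds. Then
\[
S_N^kg(x)-V^N(T-kh_N,x)\to0,
\]
uniformly over $kh_N\le T$ and over $x$ with $\cL(x)$ in a compact set.
\end{theorem}

\begin{proof}
By Theorem \ref{main1}, we may assume that $F_N\to F$. It suffices to show that the discrete values converge to the solution of \eqref{eqW}.

We have $\bE\|x+\zeta(x)-y-\zeta(y)\|^2\le(1+3Kh)\|x-y\|^2$. So $S_N$ increases a Lipschitz constant $L$ to at most $(1+2Kh)L+Kh$. By Taylor's formula, the barriers of Lemma \ref{finite} are also barriers for $S_N$. Hence \eqref{lip} holds for the discrete values on the time grid.

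Repeat the proof of Theorem \ref{stability} with $t$ restricted to the grid. Since $\|\zeta\|\le r_N$, monotonicity of $S_N$ gives, at the maximum point,
\[
\psi_N(t_N,x^N)\le S_N[\psi_N(t_N+h,\cdot)](x^N).
\]
For $y$ near $x^N$, the third derivative of $\psi_N$ at $y$ in the direction $\zeta$ is bounded by $C\E[(1+|y|+|\Pi_NX_0|)|\zeta|^3]$. Also $\bE|\zeta_i|^3\le Kr_Nh$. Expanding and dividing by $h$, we obtain \eqref{subN} up to an error $O(h_N+r_N)$. The rest of that proof is unchanged, and Theorem \ref{comparison} identifies the limit.
\end{proof}

Finally, as in the theory of graph limits \cite{LS}, compactness has a finite form. Let $F_N\in\cF_N$ and let $n$ divide $N$. Define the reduced operator
\[
F_{N,n}(t,x,p,A)=\overline F_N(t,x,p,\iota_nA),\qquad x,p\in H_n.
\]
It belongs to $\cF_n$, by the proof of Proposition \ref{recovery}. Denote its solution by $V^{N,n}$.

\begin{corollary}[Uniform reduction]
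Let $L,\delta>0$, and let $\mathcal C\subset\cP$ be compact. There is $n_0$, depending only on these data and on $d,K,T,\gamma$, with the following property. For every $n\ge n_0$, every multiple $N$ of $n$, every $F_N\in\cF_N$ and every $L$-Lipschitz $g$ with $|g|\le L$,
\[
|V^N(t,x)-V^{N,n}(t,y)|\le\delta+C\,\cW_2(\cL(x),\cL(y))\qquad\text{whenever }\cL(x),\cL(y)\in\mathcal C.
\]
Here $C$ is the constant in \eqref{lip}.
\end{corollary}

\begin{proof}
Otherwise there are counterexamples with $n\to\infty$. Along a subsequence, the data converge pointwise to some $g$, and $F_N\to F$. By \eqref{iota} and Lemma \ref{equi}, also $F_{N,n}\to F$. By Theorems \ref{stability} and \ref{comparison}, both $V^N$ and $V^{N,n}$ converge to the same function, which is $C$-Lipschitz in the measure. This is a contradiction.
\end{proof}

\end{document}
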